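\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title[Discrete rough maximal functions]{Weak type $(1,1)$ inequalities for discrete rough maximal functions: a wider range and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal function along the sequence $\lfloor h(n)\rfloor$ is of weak type $(1,1)$ whenever $h$ belongs to Mirek's family $\mathcal F_c$ and $1<c<18/13$. This includes $\lfloor n^c\rfloor$, for which the known range was $1<c<7/6$. We also prove that the inequality fails for every $h\in\mathcal F_1$. In particular, the pointwise ergodic theorem along $\lfloor n\log n\rfloor$ is false on $L^1$.
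\end{abstract}
\maketitle

\section{Introduction and statement of results}

Rosenblatt and Wierdl \cite{RW} conjectured that the pointwise ergodic theorem fails on $L^1$ along every sequence of Banach density zero. It does fail along the squares \cite{BM}, and along higher powers and the primes \cite{LaV1}. However, Buczolich \cite{B} disproved the conjecture, and Urban and Zienkiewicz \cite{UZ} showed that $\lfloor n^c\rfloor$ is a counterexample for $1<c<1.001$. Further counterexamples, random and arithmetic, are given in \cite{LaV}, \cite{C1} and \cite{BCK}.

This paper concerns the maximal functions
\begin{align*}
\mathcal M_hf(x)=\sup_{N}\frac1{|\mathbf N_h\cap[1,N]|}\Big|\sum_{n\in\mathbf N_h\cap[1,N]}f(x-n)\Big|,\qquad x\in\Z,
\end{align*}
where $\mathbf N_h=\{\lfloor h(m)\rfloor: m\in\N,\ m\ge x_0\}$ and $h$ is as in Definition \ref{def}. Mirek \cite{M} proved that $\mathcal M_h$ is of weak type $(1,1)$ for $h\in\mathcal F_c$ and $1<c<30/29$; see \cite{D} for related thin sets. He asked what happens when $c=1$, for instance for $h(x)=x\log x$. The best range so far is due to Krause and Sun \cite{KS}, who treated $h(x)=x^c$ for $1<c<7/6$. They also obtained variational estimates, which we do not consider.

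We write $A\lesssim B$ if $A\le CB$, and $A\simeq B$ if $A\lesssim B\lesssim A$. The constants may depend on $h$, on fixed cut-off functions and on an arbitrarily small $\e>0$. We put $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$.

\begin{defn}[\cite{M}]\label{def}
For $c\in[1,2)$, the family $\mathcal F_c$ consists of the functions $h:[x_0,\infty)\to[1,\infty)$ with $h',h''>0$ of the form
\begin{align*}
h(x)=C_hx^c\exp\Big(\int_{x_0}^x\frac{\vt(t)}t\,dt\Big),
\end{align*}
where $\vt\in\mathcal C^3$ and $x^j\vt^{(j)}(x)\to0$ for $0\le j\le3$. If $c=1$, it is also required that $\vt$ is positive and decreasing, $1/\vt(x)\lesssim x^\e$, $h(x)/x\to\infty$, and $x^j\vt^{(j)}(x)/\vt(x)\to0$ for $1\le j\le 3$.
\end{defn}

For $c>1$ the family contains $x^c\log^Ax$ for all $A\in\R$. The functions $x\log^Ax$ with $A>0$ and $x\log\log x$ belong to $\mathcal F_1$. Our main results are the following.

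\begin{thm}\label{thm:max}
Let $c\in(1,18/13)$ and $h\in\mathcal F_c$. Then for every $f\in\ell^1(\Z)$
\begin{align*}
\|\mathcal M_hf\|_{\ell^{1,\infty}(\Z)}\lesssim\|f\|_{\ell^1(\Z)}.
\end{align*}
\end{thm}

\begin{thm}\label{thm:neg}
Let $h\in\mathcal F_1$. More generally, let $h\in\mathcal C^2$ be such that $h'(x)\to\infty$ and $xh''(x)$ is positive and slowly varying. Then $\mathcal M_h$ is not of weak type $(1,1)$.
\end{thm}

Thus Mirek's question has a negative answer, and the lower endpoint in Theorem \ref{thm:max} cannot be included.

The proof of Theorem \ref{thm:max} uses the $\ell^2$ method of Fefferman \cite{F} and Christ \cite{C}, as do \cite{UZ}, \cite{M} and \cite{KS}. With $P=h'(N)$, that method leads to counting the pairs $m,n\simeq N$ with $h(m)-h(n)=x+O(1)$. The main term has size $N/P$, and the earlier papers estimate the error separately for each $x$. This is a lattice point problem for a convex curve, and an error $N^\theta$ is admissible when $c<2-\theta$. Even Huxley's exponent $\theta=131/208$ from \cite{H2} would therefore stop at $c=1.370\ldots$, whereas $18/13=1.384\ldots$.

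Our starting point is that the asymptotic formula may fail for about $P$ values of $x$. So it suffices to have a large values estimate for the error, which is Proposition \ref{prop:large}. We prove it by applying the method of Bombieri and Iwaniec \cite{BI}, in the form due to Iwaniec and Mozzochi \cite{IM}, to many curves at once. The Farey dissection, the double large sieve and the counting of matrices belong to that method; see \cite{H1}, where families of sums are also considered. We solve the first spacing problem with the cone estimate of Guth, Wang and Zhang \cite{GWZ}; compare \cite{LY}. The additional point here is the treatment of arbitrary, possibly clustered, sets of parameters.

The proof of Theorem \ref{thm:neg} is geometric. When $c=1$ the gaps $h'(n)$ change so slowly that a planar configuration can be embedded in $\Z$, and the averages at different scales then see its projections in different directions. The configuration is a variant of the Perron tree, in the binary form used by Keich \cite{K}. The closest earlier argument is the counterexample of Lai and Liu \cite{LL} for lacunary spherical means. It also prescribes projections, and it produces large level sets from a support bound and an $L^2$ bound, as we do.

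We do not reach the whole range $1<c<2$, in which we expect Theorem \ref{thm:max} to hold. The case $18/13\le c<2$ remains open. Tested on arithmetic progressions, the $\ell^2$ method turns into a counting problem of the same kind as the pair correlation problem for $\alpha n^{c-1}$ modulo $1$. For every $\alpha>0$ the latter has been settled for $c-1<43/117$ in \cite{RS}, and for $c-1<77/208$ in \cite{PC}.

The two theorems have the following consequences for the ergodic averages
\begin{align*}
A_{h,N}f(x)=\frac1{|\mathbf N_h\cap[1,N]|}\sum_{n\in\mathbf N_h\cap[1,N]}f(T^nx).
\end{align*}

\begin{thm}\label{thm:erg}
Let $T$ be an invertible measure preserving transformation of a $\sigma$-finite measure space $(X,\mu)$.
\begin{enumerate}
\item[(i)] If $c\in(1,18/13)$ and $h\in\mathcal F_c$, then $A_{h,N}f$ converges almost everywhere for every $f\in L^p(X,\mu)$, $1\le p<\infty$.
\item[(ii)] If $h$ is as in Theorem \ref{thm:neg}, $(X,\mu)$ is a non-atomic Lebesgue probability space and $T$ is ergodic, then there is $0\le f\in L^1(X,\mu)$ with $\limsup_NA_{h,N}f=\infty$ almost everywhere.
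\end{enumerate}
\end{thm}

Part (ii) should be compared with \cite{BW}, where $\lfloor n\log n\rfloor$ is shown to be good on $L^p$ for all $p>1$.

Section \ref{sec:basic} collects the properties of $h$ that we need, and Section \ref{sec:exp} contains the large values estimate. In Section \ref{sec:erg} we deduce Theorem \ref{thm:erg} from the other two theorems. Section \ref{sec:approx} describes the autocorrelation of the kernels. Theorems \ref{thm:max} and \ref{thm:neg} are proved in Sections \ref{sec:max} and \ref{sec:neg}.

\section{Basic properties of the function $h$}\label{sec:basic}

Let $\vp$ be the inverse of $h$ and let $a_n=\lfloor h(n)\rfloor$. Since $h'\to\infty$, the sequence $a_n$ is strictly increasing from some index $n_0$ on. Finitely many terms affect neither the maximal inequality nor convergence, so we may work with the averages over $(a_n)_{n_0\le n\le N}$.

\begin{lem}\label{lem:h}
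\begin{enumerate}
\item[(i)] If $c>1$ and $h\in\mathcal F_c$, then $h'(N)=N^{c-1+o(1)}$, and the functions $h_N(t)=h(Nt)/(Nh'(N))$ converge to $t^c/c$ in $\mathcal C^4$ on compact subsets of $(0,\infty)$.
\item[(ii)] Every $h\in\mathcal F_1$ satisfies the more general hypothesis of Theorem \ref{thm:neg}. Under that hypothesis $\sigma(N)=Nh''(N)$ satisfies $\sigma(N)=N^{o(1)}$, $\sigma(N)=o(h'(N))$ and, locally uniformly in $t>0$,
\begin{align}\label{eq:slope}
h'(tN)=h'(N)+\sigma(N)(\log t+o(1)).
\end{align}
\end{enumerate}
\end{lem}
\begin{proof}
We have $xh'=(c+\vt)h$. Differentiating three times gives $x^jh^{(j)}/h\to c(c-1)\cdots(c-j+1)$ for $j\le4$. Since $h(Nt)/h(N)\to t^c$, part (i) follows.

If $c=1$, then $xh''=(\vt+\vt^2+x\vt')h/x\sim\vt h/x$. Both $\vt$ and $h/x$ are slowly varying, because their logarithmic derivatives are $o(1/x)$. Now let $\sigma$ be slowly varying. Then $\sigma(N)=N^{o(1)}$ and $\sigma(tN)/\sigma(N)\to1$ locally uniformly, and integration gives \eqref{eq:slope}. Taking $t$ small in \eqref{eq:slope} and using $h'(tN)>0$, we get $\sigma(N)/h'(N)\to0$.
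\end{proof}

We next describe the curves $h(v+s)-h(v)=x$. Assume that $1<c<18/13$, that $N$ is large and that $C_0$ is a fixed constant. Put
\begin{align}\label{eq:par}
P=h'(N),\qquad N\le X\le C_0NP,\qquad \om=\frac X{NP},\qquad Y=\om^2N.
\end{align}
For $x\in[X,2X]$ let $I_x$ be the interval of those $s>0$ for which $h(v+s)-h(v)=x$ has a solution $v=F_x(s)$ with $v,v+s\in[N/2,3N]$. We write
\begin{align*}
\beta=h'(v+s)-h'(v),\qquad \alpha=h'(v+s)/\beta=-F_x'(s).
\end{align*}

\begin{lem}\label{lem:curve}
There are a set $\mathcal J$ of $O(1/\om)$ integers and functions $\Phi_x$ on $\mathcal A=\mathcal J+[-1/2,3/2]$ such that on $\mathcal A$
\begin{align}\label{eq:Phi}
|\Phi_x''|\simeq Y,\qquad|\Phi_x'''|\lesssim Y,\qquad|\partial_x\Phi_x'|\simeq1/P,\qquad|\partial_x\Phi_x''|\simeq\om/P.
\end{align}
Moreover, for $s\in I_x$ we have $s\simeq\om N$, $\beta\simeq\om P$, $\alpha\simeq1/\om$, $\lfloor\alpha\rfloor\in\mathcal J$ and
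\begin{align*}
\Phi_x(\alpha)=F_x(s)+\alpha s,\qquad F_x''(s)=|\Phi_x''(\alpha)|^{-1},\qquad|F_x'''(s)|\lesssim\om Y^{-2}.
\end{align*}
\end{lem}
\begin{proof}
Put $v=N\bar v$, $s=\om N\bar s$, $x=X\bar x$ and $\alpha=\bar\alpha/\om$. Then
\begin{align}\label{eq:map}
\bar x=\bar s\int_0^1h_N'(\bar v+\om\bar sy)\,dy,\qquad
\bar\alpha=\frac{h_N'(\bar v+\om\bar s)}{\bar s\int_0^1h_N''(\bar v+\om\bar sy)\,dy}.
\end{align}
These formulas make sense for all $\om\in[0,C_0]$. For $s\in I_x$ they give $\bar s,\bar\alpha\simeq1$ and $\beta\simeq\om P$. Also $h'(v)/h'(v+s)\ge6^{1-c}-o(1)>1/2$, so $\alpha>2$. We take $\mathcal J=\{j\ge2:C^{-1}\le\om j\le C\}$ with $C$ large.

If $h_N$ is replaced by $t^c/c$ and $r=\bar s/\bar v$, then \eqref{eq:map} becomes
\begin{align*}
\bar x=\bar s^c\int_0^1(r^{-1}+\om y)^{c-1}dy,\qquad\frac1{\bar\alpha}=(c-1)\int_0^r(1+\om y)^{-c}dy.
\end{align*}
This model map is a diffeomorphism of $(0,\infty)^2$ onto $\{\bar x>0,\ \bar\alpha>\om\}$. Its inverse satisfies $\bar s=\bar x^{1/c}g_\om(\bar\alpha)$ with $g_\om>0$ and $g_\om'<0$.

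By Lemma \ref{lem:h}, the map \eqref{eq:map} converges to the model in $\mathcal C^2$ on compact sets, uniformly in $\om$. So for large $N$ it has an inverse on $[1,2]\times\om\mathcal A$ which is $\mathcal C^2$-close to the inverse of the model, and this inverse recovers the points with $s\in I_x$. In the original variables,
\begin{align*}
-\partial_\alpha s\simeq Y,\qquad|\partial_\alpha^2s|\lesssim\om Y,\qquad\partial_xs\simeq1/P,\qquad-\partial_x\partial_\alpha s\simeq\om/P.
\end{align*}
Define $\Phi_x(\alpha)=v+\alpha s$. Since $\partial_\alpha v=-\alpha\,\partial_\alpha s$, we have $\Phi_x'=s$, and \eqref{eq:Phi} follows. Finally, $F_x''=-1/\partial_\alpha s$ and $|F_x'''|=|\partial_\alpha^2s|/|\partial_\alpha s|^3$.
\end{proof}

\section{Estimates for some exponential sums}\label{sec:exp}

We shall use two known results. The first is classical; see \cite[Lemma 4.8, Theorems 5.9 and 4.9]{T}.

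\begin{lem}[Van der Corput]\label{lem:vdc}
Let $f$ be real valued on $[a,b]$, and let $\Sigma=\sum_{a<s\le b}e(f(s))$.
\begin{enumerate}
\item[(i)] If $f'$ is monotone and $|f'|\le1/2$, then $\Sigma=\int_a^be(f(s))\,ds+O(1)$.
\item[(ii)] If $|f''|\simeq\lambda$ and $b-a\ge1$, then $|\Sigma|\lesssim(b-a)\lambda^{1/2}+\lambda^{-1/2}$.
\item[(iii)] If $f''\simeq\lambda$ and $|f'''|\lesssim\lambda'$, then
\begin{align*}
\Sigma=e(\tfrac18)\sum_l\frac{e(f(s_l)+ls_l)}{f''(s_l)^{1/2}}+O\big(\lambda^{-1/2}+\log(2+(b-a)\lambda)+(b-a)(\lambda\lambda')^{1/5}\big),
\end{align*}
where $l$ runs over the integers for which $f'(s_l)=-l$ has a solution $s_l\in[a,b]$.
\end{enumerate}
\end{lem}

\begin{thm}[{\cite[Theorem 1.1]{GWZ}}]\label{thm:gwz}
Let $0<\Delta\le1$. Cover the $\Delta$-neighbourhood of the cone $\{\lambda_1^2+\lambda_2^2=\lambda_3^2,\ 1/2\le\lambda_3\le1\}$ by finitely overlapping sectors $\theta$ of dimensions $\Delta\times\Delta^{1/2}\times1$. If $F=\sum_\theta F_\theta$ has Fourier support in this neighbourhood and $\widehat{F_\theta}$ is supported in $\theta$, then
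\begin{align*}
\|F\|_{L^4(\R^3)}\lesssim\Delta^{-\e}\Big\|\Big(\sum_\theta|F_\theta|^2\Big)^{1/2}\Big\|_{L^4(\R^3)}.
\end{align*}
\end{thm}

In the rest of this section $Y\ge2$, $D\ge1$ and $0<\om\lesssim1$ are arbitrary parameters, and $I$ is an interval of length $O(Y/\om)$. For $t\in I$ we are given real functions $\Phi_t\in\mathcal C^3([-1/2,3/2])$, with $\Phi_t'$ and $\Phi_t''$ of class $\mathcal C^1$ in $t$, such that
\begin{align}\label{eq:hyp}
|\Phi_t''|\simeq Y,\qquad|\Phi_t'''|\lesssim Y,\qquad|\partial_t\Phi_t'|\simeq1,\qquad|\partial_t\Phi_t''|\simeq\om.
\end{align}
We are also given weights $w_t(\alpha,r)$ on $[0,1]\times\R$ which vanish unless $r\in[1/2,2]$. They are uniformly Lipschitz in $\alpha$ and uniformly bounded in $\mathcal C^2$ as functions of $r$. Put
\begin{align*}
S(t)=\sum_{d\ge1}\sum_{0\le l<d}w_t(l/d,d/D)\,e\big(d\,\Phi_t(l/d)\big).
\end{align*}

\begin{prop}\label{prop:large}
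Assume that $\rho=DY^{-5/13}$ satisfies $\rho\le1$ and $\rho^5\le\om$. Then for every $1/D$-separated set $\mathcal T\subset I$
\begin{align*}
\sum_{t\in\mathcal T}|S(t)|\lesssim Y^\e\rho^{1/4}(YD)^{1/2}(|\mathcal T|+D).
\end{align*}
\end{prop}

The proof requires three lemmas. The first is a fourth moment estimate. Let
\begin{align*}
\Omega=\{y\in[0,\infty)^2:1/4\le y_1+y_2\le2\},\qquad\Theta_b(y)=\frac{y_2^2}{y_1+by_2}.
\end{align*}

\begin{lem}\label{lem:first}
Let $L_1\ge L_2\ge1$, $0<\Delta\le1$ and $b\in[1/2,2]$. Let $\mathcal Q$ be a set of points $\xi\in\Z^2$ with $y(\xi)=(\xi_1/L_1,\xi_2/L_2)\in\Omega$, and put
\begin{align*}
\mathcal S(u,A,b)=\sum_{\xi\in\mathcal Q}e\big(u\cdot\xi+\Delta^{-1}A\,\Theta_b(y(\xi))\big).
\end{align*}
Then for every fixed $C$
\begin{align*}
\int_{-C}^C\int_{\T^2}|\mathcal S(u,A,b)|^4\,du\,dA\lesssim(L_1/\Delta)^\e(L_1L_2)^2\big(1+L_1L_2^{-2}+L_1^2\Delta\big).
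\end{align*}
\end{lem}
\begin{proof}
The points $\lambda(\xi)=(y_1+by_2,\,y_2,\,\Theta_b(y))$, where $y=y(\xi)$, lie in a fixed compact part of the cone $\lambda_1\lambda_3=\lambda_2^2$ with $\lambda_1\simeq1$. After splitting $\mathcal Q$ into $O(1)$ sets and making linear changes of variables, we may therefore apply Theorem \ref{thm:gwz} to
\begin{align*}
F(z)=\chi(\delta z_1)\chi(\delta z_2)\chi(\Delta z_3)\sum_{\xi\in\mathcal Q}e(\lambda(\xi)\cdot z).
\end{align*}
Here $\chi$ is a Schwartz function with $|\chi|\ge1$ on $[-C,C]$ and with small Fourier support, and each term of the sum is assigned to one sector.

Let $\delta\to0$. By periodicity in $(z_1,z_2)$, the integral in the lemma is $\lesssim\delta^2\Delta\|F\|_4^4$. If $\xi$ and $\xi'$ are assigned to the same sector, then $|\det(\xi,\xi')|\lesssim L_1L_2\Delta^{1/2}$. Expanding the square function, we thus bound the integral by $\Delta^{-\e}\sum_{k\in\Z^2}r(k)^2$, where
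\begin{align*}
r(k)=|\{\xi\in\mathcal Q:\xi-k\in\mathcal Q,\ |\det(\xi,k)|\lesssim L_1L_2\Delta^{1/2}\}|.
\end{align*}
We have $r(0)\lesssim L_1L_2$, and $r(k)=0$ unless $|k|\lesssim L_1$. Let $k\ne0$ and $g=\gcd(k_1,k_2)$. Then $\det(\xi,k)$ is a multiple of $g$, and each value is taken by $O(L_1g/|k|)$ points $\xi$. Hence $r(k)\lesssim(g+L_1L_2\Delta^{1/2})L_1/|k|$. Writing $k=gk'$, we get $\sum_kg^2|k|^{-2}\lesssim\sum_{k'\neq0}L_1|k'|^{-3}\lesssim L_1$. Therefore
\begin{align*}
\sum_{k\ne0}r(k)^2\lesssim L_1^3+L_1^4L_2^2\Delta\log(2L_1),
\end{align*}
and the lemma follows.
\end{proof}

The second lemma bounds the set on which a convex function is close to a line with integer coefficients.

\begin{lem}\label{lem:res}
Let $f\in\mathcal C^2([0,1])$ satisfy $|f''|\simeq\sigma$, where $0<\sigma\lesssim D\Lambda^2$ and $\Lambda>0$. Let $E$ be the set of $\alpha\in[0,1]$ for which there is $z\in\Z^2$ with
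\begin{align}\label{eq:res}
|f(\alpha)-z_1-z_2\alpha|\lesssim1/D,\qquad|f'(\alpha)-z_2|\lesssim\Lambda.
\end{align}
Then $|E|\lesssim\Lambda/D+\sigma^{1/6}D^{-1/2}+(\sigma D)^{-1/2}$. If moreover $|f'|\le1/2$ and $|f'|\simeq y$, then $|E|\lesssim\Lambda/D+(yD)^{-1}$.
\end{lem}
\begin{proof}
Let $\lambda_0=(\sigma/D)^{1/2}$. For $\lambda=2^k\lambda_0\lesssim\Lambda$, $k\ge0$, consider the solutions $(\alpha,z)$ of \eqref{eq:res} with $\lambda/2<|f'(\alpha)-z_2|\le\lambda$, where the lower bound is omitted if $k=0$. For each $z$ the corresponding $\alpha$ form a set of measure $O(1/(D\lambda))$. We claim that only $O(1+\lambda^2+\sigma^{2/3})$ points $z$ occur. Summing over $k$ then gives the first assertion.

If $\sigma\le1+\lambda$, there are $O(1+\lambda)$ values of $z_2$, and for each of them $O(1+\lambda)$ values of $z_1$. Suppose that $\sigma>1+\lambda$. Extend $f$ to $\R$ keeping $|f''|\simeq\sigma$, and let $f^*(z_2)$ be the critical value of $f(\alpha)-z_2\alpha$. Then $|(f^*)''|\simeq1/\sigma$, the integer $z_2$ lies in an interval of length $O(\sigma)$, and $|f^*(z_2)-z_1|\lesssim\lambda^2/\sigma$. If $\lambda^2\ge\sigma$, this proves the claim. Otherwise we use the Fej\'er kernel of degree $M\simeq\min\{\sigma/\lambda^2,\sigma^{1/3}\}$ and Lemma \ref{lem:vdc}(ii). They bound the number of points by a multiple of
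\begin{align*}
\frac\sigma M+\frac1M\sum_{1\le m\le M}\Big|\sum_{z_2}e(mf^*(z_2))\Big|\lesssim\frac\sigma M+(\sigma M)^{1/2}\lesssim\lambda^2+\sigma^{2/3}.
\end{align*}

For the second assertion, note that $|f'-z_2|\simeq|z_2|$ when $z_2\ne0$. Such a $z_2$ admits $O(|z_2|)$ values of $z_1$, each contributing measure $O(1/(D|z_2|))$. For $z_2=0$ there are $O(1)$ values of $z_1$, each contributing $O(1/(yD))$.
\end{proof}

From now on we write
\begin{align*}
Y=U^{130},\qquad D=\rho U^{50}.
\end{align*}
The trivial bound is $|S(t)|\lesssim D^2=\rho^{3/2}U^{10}(YD)^{1/2}$. It proves Proposition \ref{prop:large} when $\rho\le U^{-8}$ or $Y\lesssim1$. So we assume that $Y$ is large and $U^{-8}\le\rho\le1$.

\begin{lem}\label{lem:main}
Let $U^{35}\le R\le U^{36}$ and $0<\tau\le R^4/D$. Partition $\R$ into intervals of length $\tau/\om$. Let $\mathcal T\subset I$ be a $1/D$-separated set which meets $J$ of these intervals and has at most $H$ points in each. Then
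\begin{align*}
\sum_{t\in\mathcal T}|S(t)|\lesssim Y^\e JH(YD)^{1/2}\big(\rho^{1/2}+(\kappa_1\kappa_2\kappa_3)^{1/4}\big),
\end{align*}
where, with $m=\min\{1,R^4/(D\tau J)\}$,
\begin{gather*}
\kappa_1=\frac1H+\frac{R^2U^{10}}{D^2}+\frac{\tau^{1/6}}{D^{1/2}}+\frac1{(\om D)^{1/2}},\\
\kappa_2=1+\frac{RU^{15}}D+\frac{DR^2U^{10}}Y,\qquad
\kappa_3=\frac{D^4R^2}{Y^2}+\frac{mD^6}{R^8}.
\end{gather*}
\end{lem}
\begin{proof}
Let $\mathcal T_1,\dots,\mathcal T_J$ be the nonempty intersections of $\mathcal T$ with the intervals, and fix $t_i\in\mathcal T_i$.

\smallskip\noindent\emph{Step 1. The Farey dissection.}
Starting from $[0,1)$, cut an interval at the mediant of its endpoints as long as the product of their denominators is less than $R^2$. This partitions $[0,1)$ into half-open arcs $\fa$. Each arc has endpoints $a/q$ and $a'/q'$ with $q<q'$, $a'q-aq'=\pm1$ and
\begin{align*}
q(q'-q)<R^2\le qq'.
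\end{align*}
It has length $1/(qq')$, and it is determined by $q$, $q'$ and the sign. For a given $q$ there are $O(\min\{q,R^2/q\})$ values of $q'$, and $q'\simeq\max\{q,R^2/q\}$.

Sort the arcs into $O(\log^2Y)$ classes according to the sign and to the dyadic ranges $q\in[Q_1,2Q_1)$, $q'\in[Q_2,2Q_2)$. Fix a class, let $W$ be the number of its arcs, and put $Q^2=Q_1Q_2$. Then
\begin{align}\label{eq:W}
W\lesssim\min\{Q_1,R\}^2,\qquad Q\simeq\max\{Q_1,R\},\qquad W/Q^2\lesssim R^2/Q_2^2.
\end{align}
The pairs $(d,l)$ with $l/d\in\fa$ are the points $\xi_1(q,a)+\xi_2(q',a')$ with integers $\xi_1,\xi_2\ge0$, where one of the two axes is excluded according to the sign. Put $L_1=D/Q_1$ and $L_2=D/Q_2$. There are $O(L_1+L_1L_2)$ such pairs with $d\le2D$. So if $Q_2>RU^5$, the class contributes to $S(t)$ at most a multiple of
\begin{align*}
W(L_1+L_1L_2)\lesssim RD+D^2U^{-10}\lesssim\rho^{1/2}(YD)^{1/2}.
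\end{align*}

We may thus assume that $Q_2\le RU^5$. Since $D\ge U^{42}$, we then have
\begin{align*}
L_2\ge1,\qquad\Delta:=Q^4/(YD)\le1,\qquad YD\lesssim Q^6.
\end{align*}
On each arc we replace $w_t(l/d,d/D)$ by $w_t(a/q,d/D)$. The total error is $O(D^2R^{-2})$ for each $t$, which is acceptable. Let $S_\fa(t)$ be the resulting sum over $l/d\in\fa$. It remains to estimate $\Sigma=\sum_\fa\sum_{t\in\mathcal T}|S_\fa(t)|$, where $\fa$ runs over the class.

\smallskip\noindent\emph{Step 2. Reduction to the sums of Lemma \ref{lem:first}.}
Let $\ell_t$ be the affine function tangent to $\Phi_t$ at $a/q$. Put
\begin{align*}
v(t)=\big(q\ell_t(a/q),\,q'\ell_t(a'/q')\big),\qquad
A(\fa,t)=\frac{Q_1^3\Phi_t''(a/q)}{2Yq^3},\qquad b(\fa)=\frac{q'Q_1}{qQ_2}.
\end{align*}
Then $|A|\simeq1$ and $b\in[1/2,2]$. With $y=y(\xi)$ we have
\begin{align*}
d=\frac{qD}{Q_1}(y_1+by_2),\qquad\frac ld-\frac aq=\pm\frac{\xi_2}{qd}=\pm\frac{Q_1}{q^2Q_2}\cdot\frac{y_2}{y_1+by_2}.
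\end{align*}
In particular $y\in\Omega$ when $d\in[D/2,2D]$. Taylor's formula gives
\begin{align*}
d\,\Phi_t(l/d)=v(t)\cdot\xi+\Delta^{-1}A(\fa,t)\Theta_{b(\fa)}(y)+\mathcal E(y),
\end{align*}
where $\mathcal E$ has $\mathcal C^2$ norm $O(YDQ^{-6})=O(1)$ on a fixed neighbourhood of $\Omega$.

Let $\mathcal Q$ be the set of $\xi\in\Z^2$ with $y(\xi)\in\Omega$, less the excluded axis. It is the same for all arcs of the class. Tile a bounded rectangle containing all the points $(A,b)$ with squares $\square$ of side $\Delta$. By Lemma \ref{lem:first}, applied with one value of $b$ in each row, we can choose points $(A_\square,b_\square)\in\square$ such that the integrals $Z_\square=\int_{\T^2}|\mathcal S(u,A_\square,b_\square)|^4du$ satisfy
\begin{align}\label{eq:Z}
\sum_\square Z_\square\lesssim Y^\e\Delta^{-2}(L_1L_2)^2\kappa_2.
\end{align}
Here we used $L_1L_2^{-2}=Q_2^2/(Q_1D)\lesssim Q_2^3/(R^2D)$ and $L_1^2\Delta=DQ_2^2/Y$.

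Let $\square=\square(\fa,i)$ be the square containing $(A(\fa,t_i),b(\fa))$. For $t\in\mathcal T_i$ we have $|A(\fa,t)-A(\fa,t_i)|\lesssim\tau/Y\lesssim\Delta$. Therefore
\begin{align*}
S_\fa(t)=\sum_{\xi\in\mathcal Q}\widetilde w(y(\xi))\,e\big(v(t)\cdot\xi+\Delta^{-1}A_\square\Theta_{b_\square}(y(\xi))\big),
\end{align*}
where $\widetilde w$ depends on $\fa$ and $t$, is supported in a fixed compact set and has $\mathcal C^2$ norm $O(1)$. Fourier inversion for $\widetilde w$, the Cauchy--Schwarz inequality and Plancherel's theorem give
\begin{align}\label{eq:loc}
|S_\fa(t)|^2\lesssim\int_{\R^2}\big|\mathcal S\big(v(t)+(\zeta_1/L_1,\zeta_2/L_2),A_\square,b_\square\big)\big|^2\frac{d\zeta}{(1+|\zeta|)^4}.
\end{align}

\smallskip\noindent\emph{Step 3. The large sieve.}
Let $n(\fa,i)$ be the number of pairs $(t,t')\in\mathcal T_i^2$ with
\begin{align}\label{eq:close}
\|v_j(t)-v_j(t')\|\le1/L_j\qquad\text{for }j=1,2.
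\end{align}
The function
\begin{align*}
u\mapsto|\{t\in\mathcal T_i:\|u_j-v_j(t)\|\le1/(2L_j)\text{ for }j=1,2\}|
\end{align*}
has squared $L^2(\T^2)$ norm at most $n(\fa,i)/(L_1L_2)$. Split the integral in \eqref{eq:loc} into unit squares, sum over $t$, and apply the Cauchy--Schwarz inequality in $u$. This gives $\sum_{t\in\mathcal T_i}|S_\fa(t)|^2\lesssim(L_1L_2\,n(\fa,i)Z_\square)^{1/2}$, and so
\begin{align*}
\sum_{t\in\mathcal T_i}|S_\fa(t)|\lesssim H^{1/2}\big(L_1L_2\,n(\fa,i)Z_{\square(\fa,i)}\big)^{1/4}.
\end{align*}
Let $\mathcal B$ be the number of quadruples $(\fa,i,\tilde\fa,\tilde\imath)$ with $\square(\fa,i)=\square(\tilde\fa,\tilde\imath)$. Then $\big(\sum_{\fa,i}Z_{\square(\fa,i)}^{1/2}\big)^2\le\mathcal B\sum_\square Z_\square$. By H\"older's inequality with exponents $4,4,2$,
\begin{align}\label{eq:sieve}
\Sigma^4\lesssim H^2L_1L_2\cdot WJ\cdot\sum_{\fa,i}n(\fa,i)\cdot\mathcal B\sum_\square Z_\square.
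\end{align}

\smallskip\noindent\emph{Step 4. The estimate for $n(\fa,i)$.}
Let $t\ne t'$ belong to $\mathcal T_i$, and put $f=\Phi_t-\Phi_{t'}$. By \eqref{eq:hyp}, $|f'|\simeq|t-t'|$ and $|f''|\simeq\sigma$, where $\sigma=\om|t-t'|\le\tau\lesssim Q^4/D$.

Suppose that \eqref{eq:close} holds for the arc $\fa$. Since $(q,a),(q',a')$ is a basis of $\Z^2$, there is $z\in\Z^2$ such that the affine function $\ell_t(\alpha)-\ell_{t'}(\alpha)-z_1-z_2\alpha$ has modulus at most $1/D$ at both endpoints of $\fa$. Its slope is then $O(Q^2/D)$. On $\fa$ the function $f-(\ell_t-\ell_{t'})$ is $O(\sigma Q^{-4})$, and its derivative is $O(\sigma Q^{-2})$. So \eqref{eq:res} holds on all of $\fa$, with $\Lambda=Q^2/D$. Hence at most $O(Q^2|E|)$ arcs satisfy \eqref{eq:close}, where $E$ is the set from Lemma \ref{lem:res}.

Let $c_0>0$ be a small constant. If $|t-t'|>c_0$, then $\om\lesssim\sigma\le\tau$, and the first bound of that lemma gives $|E|\lesssim\kappa_1$. If $|t-t'|\le c_0$, the second bound gives $|E|\lesssim\kappa_1+(D|t-t'|)^{-1}$. By separation, the sum of the last term over $t'$ is $O(\log Y)$. The pairs $t=t'$ contribute at most $WJH$. Thus
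\begin{align}\label{eq:n}
\sum_{\fa,i}n(\fa,i)\lesssim JH^2Q^2\kappa_1\log Y.
\end{align}

\smallskip\noindent\emph{Step 5. The estimate for $\mathcal B$.}
Consider a quadruple counted by $\mathcal B$. Let $\gamma\in SL_2(\Z)$ send the columns $(a,q)$ and $(a',q')$ to $(\tilde a,\tilde q)$ and $(\tilde a',\tilde q')$. Denote its rows by $(k_3,k_4)$ and $(k_1,k_2)$, and put $\alpha=a/q$. From $|b(\fa)-b(\tilde\fa)|\le\Delta$ we get
\begin{align*}
|k_1|=|q\tilde q'-q'\tilde q|\lesssim\Delta Q^2.
\end{align*}
Furthermore,
\begin{align}\label{eq:range}
\alpha\in[0,1],\qquad k_1\alpha+k_2=\frac{\tilde q}q\in[1/2,2],\qquad\gamma\alpha=\frac{k_3\alpha+k_4}{k_1\alpha+k_2}\in[0,1].
\end{align}
For a given $k_1$, these conditions leave $O(1+|k_1|)$ matrices. Indeed, this is clear if $k_1=0$. Otherwise $|k_2|,|k_3|\le|k_1|+2$ and $k_2k_3\equiv1\pmod{k_1}$.

Let $C$ be a large constant. There are $O(1)$ matrices with $|k_1|\le C$. Given such a matrix and $(\fa,i)$, the arc $\tilde\fa$ is determined. Since $|\partial_tA|\simeq\om/Y$, the point $t_{\tilde\imath}$ lies in an interval of length $O(Y\Delta/\om)$. So the number of choices of $\tilde\imath$ is
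\begin{align*}
\lesssim\min\{J,\,1+Q^4/(D\tau)\}\lesssim(Q/R)^4Jm.
\end{align*}
As $W\lesssim R^2$, these matrices contribute $O(J^2Q^4m/R^2)$.

Now fix $\gamma$ with $|k_1|>C$, and fix $i$ and $\tilde\imath$. The condition $|A(\fa,t_i)-A(\tilde\fa,t_{\tilde\imath})|\le\Delta$ implies
\begin{align*}
3\log(k_1\alpha+k_2)+\log|\Phi_{t_i}''(\alpha)|-\log|\Phi_{t_{\tilde\imath}}''(\gamma\alpha)|=O(\Delta).
\end{align*}
On the interval defined by \eqref{eq:range}, the derivative of the left side is $3k_1/(k_1\alpha+k_2)+O(1)$, which has size $\simeq|k_1|$. So $\alpha$ lies in an interval of length $O(\Delta/|k_1|)$. This leaves $O(1+\Delta Q^2/|k_1|)=O(\Delta Q^2/|k_1|)$ arcs $\fa$. Summing over $\gamma$, $i$ and $\tilde\imath$, we conclude that
\begin{align}\label{eq:B}
\mathcal B\lesssim J^2Q^4(\Delta^2+mR^{-2}).
\end{align}

\smallskip\noindent\emph{Step 6. Conclusion.}
Insert \eqref{eq:W}, \eqref{eq:Z}, \eqref{eq:n} and \eqref{eq:B} into \eqref{eq:sieve}. Since $L_1L_2=D^2/Q^2$ and $\Delta^{-1}\lesssim YD/R^4$, we obtain
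\begin{align*}
\Sigma^4\lesssim Y^{2\e}(JH)^4\kappa_1\kappa_2D^6(R^2+m\Delta^{-2})\lesssim Y^{2\e}(JH)^4(YD)^2\kappa_1\kappa_2\kappa_3.
\end{align*}
Summing over the classes completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
The assumptions give $(\om D)^{-1/2}\le\rho^{-3}U^{-25}\le\rho^{-2}U^{-17}$. We use Lemma \ref{lem:main} with two sets of parameters. The last three columns show the resulting upper bounds, up to constants.
\begin{align*}
\begin{array}{c|cccc|ccc}
&R&\tau&H&J&\kappa_1&\kappa_2&\kappa_3\\\hline
\text{(a)}&U^{35}&U^{90}&\lceil\rho U^{10}\rceil&\ge U^{10}&\rho^{-2}U^{-10}&\rho^{-1}&\rho^4U^{10}\\
\text{(b)}&U^{36}&U^{64}&\lceil\rho U^{14}\rceil&1&\rho^{-2}U^{-14}&\rho^{-1}U^2&\rho^4U^{12}
\end{array}
\end{align*}
In both cases $\kappa_1\kappa_2\kappa_3\lesssim\rho$. So the lemma gives the bound $VJH$, where $V=Y^\e\rho^{1/4}(YD)^{1/2}$.

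We start with (a). The interval $I$ meets $O(U^{40})$ intervals of the partition. In each of them divide the points of $\mathcal T$ into groups of $H$ points, the last group possibly smaller. Let the $k$-th layer be the union of all the $k$-th groups, and let $J_k$ be the number of intervals that it meets. Then
\begin{align*}
\sum_kJ_kH\lesssim|\mathcal T|+U^{40}H\lesssim|\mathcal T|+D.
\end{align*}
Hence the layers with $J_k\ge U^{10}$ contribute $O(V(|\mathcal T|+D))$.

The remaining layers lie together in fewer than $U^{10}$ intervals of length $U^{90}/\om$. These meet $O(U^{36})$ intervals of length $U^{64}/\om$. In each of the latter we divide the remaining points into groups of $H=\lceil\rho U^{14}\rceil$ points, and we apply (b) to each group. The total is $O(V(|\mathcal T|+U^{36}H))=O(V(|\mathcal T|+D))$.
\end{proof}

\section{Proof of Theorem \ref{thm:erg}}\label{sec:erg}

In this section we assume Theorems \ref{thm:max} and \ref{thm:neg}.

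\smallskip\noindent\emph{Part (i).}
By Theorem \ref{thm:max}, interpolation and Calder\'on's transference principle, it suffices to prove convergence for $f\in L^1\cap L^\infty$. We first note that for all $\theta\in\R$
\begin{align}\label{eq:weyl}
\Big|\sum_{n_0\le n\le N}e(\theta h(n))-\int_{n_0}^Ne(\theta h(u))\,du\Big|\lesssim(1+|\theta|)N^{3/4}.
\end{align}
Indeed, consider a subinterval of $[M,2M]$. If $|\theta|h'(2M)\le1/2$, the difference is $O(1)$ by Lemma \ref{lem:vdc}(i). Otherwise the integral is $O(1)$, and the sum is $\lesssim|\theta|^{1/2}M^{c/2+\e}+M^{1/2}$ by Lemma \ref{lem:vdc}(ii). In particular, $h(n)$ is equidistributed modulo $1$.

Let $0<\delta<1/2$. Let $\Lambda$ be the convolution of $\ind_{[0,1)}$ with a smooth probability density supported in $[-\delta,\delta]$, and put $f_t=\sum_k\Lambda(t-k)f\circ T^k$. Then $|f_t|\le\|f\|_\infty$, and $f_t=f\circ T^{\lfloor t\rfloor}$ when $\|t\|>\delta$. By Poisson summation,
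\begin{align*}
\sum_k\Lambda(t-k)e(k\theta)=\sum_j\widehat\Lambda(\theta+j)e((\theta+j)t).
\end{align*}
So \eqref{eq:weyl} and the spectral theorem show that
\begin{align*}
\frac1N\sum_{n_0\le n\le N}f_{h(n)}-\frac1N\int_{n_0}^Nf_{h(u)}\,du
\end{align*}
has $L^2$ norm $O_\delta(N^{-1/4}\|f\|_2)$. This difference therefore tends to $0$ almost everywhere along the cubes. Since $f$ is bounded, it does so along all $N$.

By Birkhoff's theorem, $y^{-1}\int_0^yf_t\,dt$ converges almost everywhere to a function $f^*$ independent of $\delta$. The weight $\vp'$ is positive and decreasing and has divergent integral. Hence, substituting $t=h(u)$ and integrating by parts, we see that $N^{-1}\int_{n_0}^Nf_{h(u)}\,du\to f^*$. By equidistribution, $\limsup_N|A_{h,N}f-f^*|\le4\delta\|f\|_\infty$ almost everywhere. Now let $\delta\to0$.

\smallskip\noindent\emph{Part (ii).}
The operators $A_{h,N}$ are positive and commute with the ergodic transformation $T$. By Sawyer's theorem \cite{S}, if $\sup_N|A_{h,N}f|<\infty$ almost everywhere for every $f\in L^1$, then this supremum is of weak type $(1,1)$ on $X$. Rokhlin's lemma would transfer that inequality to $\Z$, contradicting Theorem \ref{thm:neg}. So there is $0\le g\in L^1$ with $\sup_NA_{h,N}g=\infty$ on a set of positive measure. By ergodicity, $f=\sum_{k\ge0}2^{-k}g\circ T^k$ has the required property.\qed

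\section{Necessary approximations}\label{sec:approx}

Let $1<c<18/13$ and $h\in\mathcal F_c$. Fix a smooth function $0\le\eta\le1$ supported in $[3/4,9/4]$ and equal to $1$ on $[1,2]$. Fix also an even Schwartz function $\psi\ge0$ such that $\psi\ge1$ on $[-1,1]$ and $\widehat\psi$ is supported in $(-1/2,1/2)$. For large $N$ and $x\in\Z$ define
\begin{align*}
K_N(x)=\frac1N\sum_n\eta\Big(\frac nN\Big)\psi(x-h(n)),\qquad
K_N^0(x)=\frac1N\int\eta\Big(\frac uN\Big)\psi(x-h(u))\,du.
\end{align*}
Put $E_N=K_N-K_N^0$ and $G_N=E_N*\widetilde E_N$, where $\widetilde E_N(x)=E_N(-x)$. As before $P=h'(N)$, so that $P\le N^{5/13}$. We choose $C_0$ such that $h(3N)\le C_0NP/2$ for all large $N$.

\begin{prop}\label{prop:auto}
There are $\delta>0$ and functions $G_N'\ge0$ with $\|G_N'\|_{\ell^1(\Z)}\lesssim1/N$ such that for all large $N$ and all $x\in\Z$
\begin{align*}
|G_N(x)|\lesssim\frac{\ind_{|x|\le N}}{NP}+N^{-\delta}\,\frac{\ind_{|x|\le C_0NP}}{NP}+G_N'(x).
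\end{align*}
\end{prop}
\begin{proof}
Let $\Psi=\psi*\psi$. By Poisson summation, $\sum_{k\in\Z}\psi(k-y)\psi(k-y')=\Psi(y-y')$ for real $y,y'$. Hence $N^2K_N*\widetilde K_N$ equals
\begin{align*}
\mathcal R(x)=\sum_{m,n}\eta\Big(\frac mN\Big)\eta\Big(\frac nN\Big)\Psi(x-h(m)+h(n)),
\end{align*}
and $N^2K_N^0*\widetilde K_N^0$ is the corresponding double integral $\mathcal R_0(x)$.

The function $k(y)=\eta(\vp(y)/N)\vp'(y)$ satisfies $|k|\lesssim1/P$ and $|k'|\lesssim1/(NP^2)$. Each of the two mixed terms in $N^2G_N$ is the sum over the integers of a function $\eta(v/N)(\Psi*k)(h(v)\pm x)$. This function has total variation $O(1/P)$ and integral $\mathcal R_0(x)$. Therefore
\begin{align}\label{eq:GR}
N^2G_N(x)=\mathcal R(x)-\mathcal R_0(x)+O(1/P),\qquad\mathcal R_0(x)\lesssim N/P.
\end{align}
For $|x|>C_0NP$ we have $|G_N(x)|\lesssim|x|^{-10}$, and we include this part in $G_N'$. Below we write $g_s(v)=h(v+s)-h(v)$. When $s>0$ and $v,v+s\simeq N$, we have $g_s\simeq sP$, $g_s'\simeq sP/N$ and $|g_s''|\lesssim sP/N^2$.

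\smallskip\noindent\emph{The range $|x|\le N$.}
The terms with $m=n$ contribute $O(\Psi(x)/N)$ to $N^{-2}\mathcal R(x)$, and we include this in $G_N'$. By symmetry it remains to consider $m=n+s$ with $s\ge1$. There are $O(|x|/P)$ values of $s$ with $sP\simeq|x|$, and for each of them the sum over $n$ is $O(1+N/(sP))$. For the other values $|x-g_s(n)|\gtrsim sP$, and the sum over $n$ is $O(N(sP)^{-2})$. The total is $O(N/P)$, as required.

\smallskip\noindent\emph{The range $N<|x|\le C_0NP$.}
Since $G_N$ is even, we may take $x\in[X,2X]$ and use the notation of \eqref{eq:par} and Lemma \ref{lem:curve}. Note that $\om P\ge1$. Write $F=F_x(s)$ and $\eta_x(s)=\eta(F/N)\eta((F+s)/N)$.

Put $m=n+s$ in $\mathcal R(x)$. The terms with $|x-g_s(n)|>N^{1/10}$ are negligible, and the others have $s\in I_x$. For $s\in I_x$ and $|n-F|\lesssim N^{1/10}/\beta$ we have
\begin{align*}
x-g_s(n)=\beta(F-n)+O(N^{-4/5}),\qquad\eta\Big(\frac nN\Big)\eta\Big(\frac{n+s}N\Big)=\eta_x(s)+O(N^{-9/10}).
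\end{align*}
Hence, by Poisson summation in $n$,
\begin{align*}
\mathcal R(x)&=\sum_{s\in I_x}\eta_x(s)\sum_{n\in\Z}\Psi(\beta(F-n))+O(N^{3/10})\\
&=\sum_{d\in\Z}\sum_{s\in I_x}\frac{\eta_x(s)}\beta\widehat\Psi\Big(\frac d\beta\Big)e(dF_x(s))+O(N^{3/10}).
\end{align*}
The same argument gives $\mathcal R_0(x)=\widehat\Psi(0)\int_{I_x}\eta_x(s)\beta^{-1}ds+O(N^{3/10})$.

Only $|d|\lesssim\om P$ contribute. The weight $\eta_x(s)\beta^{-1}\widehat\Psi(d/\beta)$ has total variation $O(1/(\om P))$ in $s$. So the term $d=0$ equals $\mathcal R_0(x)+O(N^{3/10})$. The terms $d$ and $-d$ are complex conjugates. For $d\ge1$ we apply partial summation and Lemma \ref{lem:vdc}(iii), with
\begin{align*}
f=dF_x,\qquad\lambda=d/Y,\qquad\lambda'=d\om/Y^2,\qquad b-a\lesssim Y/\om.
\end{align*}
The error in that lemma is $O(N^{1/2}+(dN)^{2/5})=O(N^{36/65})$. It has the same order after we insert the weights and sum over $d$. The stationary point $s_l$ is the point with $\alpha=l/d$, and there $f(s_l)+ls_l=d\,\Phi_x(l/d)$ and $f''(s_l)=d/|\Phi_x''(l/d)|$.

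Insert a smooth dyadic partition of unity $\sum_D\chi(d/D)$ with $\chi$ supported in $[1/2,2]$, and sort the terms by $j=\lfloor l/d\rfloor$. With \eqref{eq:GR} we obtain
\begin{align}\label{eq:GS}
N^2|G_N(x)|\lesssim N^{36/65}+\frac1{\om P}\sum_{1\le D\lesssim\om P}\ \sum_{j\in\mathcal J}\Big(\frac YD\Big)^{1/2}|S_{D,j}(x/P)|,
\end{align}
where $D$ is dyadic. Here $S_{D,j}(t)$, with $t=x/P$, is the sum from Section \ref{sec:exp} with phase $\alpha\mapsto\Phi_x(j+\alpha)$ and weight
\begin{align*}
w_t(\alpha,r)=\chi(r)\,\eta_x(s)\,\frac{\om P}\beta\,\widehat\Psi\Big(\frac{Dr}\beta\Big)\Big(\frac{|\Phi_x''(j+\alpha)|}{Yr}\Big)^{1/2}.
\end{align*}
In this formula $s$ and $\beta$ are taken at the point with slope $j+\alpha$, and the weight is $0$ if $I_x$ contains no such point. By Lemma \ref{lem:curve} the weights have the required regularity and \eqref{eq:hyp} holds. The parameter $t$ ranges over an interval of length $X/P=Y/\om$, and $N^{3/13}\le Y\lesssim N$.

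Choose $0<\delta<1/100$ with $c-1<5/13-13\delta$. Then
\begin{align*}
\rho=DY^{-5/13}\lesssim\om^{3/13}PN^{-5/13}\lesssim\om^{3/13}N^{-13\delta}.
\end{align*}
So for large $N$ we have $\rho\le N^{-12\delta}$ and $\rho^5\le\om$. Let $\mathcal X\subset[X,2X]\cap\Z$, and split it into residue classes modulo $\lceil P/D\rceil$. There are $O(P/D)$ classes, and in each of them the points $x/P$ are $1/D$-separated. Proposition \ref{prop:large} gives
\begin{align*}
\sum_{x\in\mathcal X}|S_{D,j}(x/P)|\lesssim N^{\e-3\delta}(YD)^{1/2}(|\mathcal X|+P).
\end{align*}
Now use \eqref{eq:GS} together with $|\mathcal J|\lesssim1/\om$, $Y/\om^2=N$ and $N/P\ge N^{40/65}$, and sum over dyadic $X$. It follows that for every set $\mathcal X$ of integers with $N<|x|\le C_0NP$
\begin{align}\label{eq:avg}
\sum_{x\in\mathcal X}|G_N(x)|\lesssim N^{-2\delta}\,\frac{|\mathcal X|+P}{NP}.
\end{align}
Take for $\mathcal X$ the set of all $x$ in this range with $|G_N(x)|>N^{-\delta}/(NP)$. For large $N$, \eqref{eq:avg} forces $|\mathcal X|\le P$, and then it gives $\sum_{x\in\mathcal X}|G_N(x)|\lesssim1/N$. We include $|G_N|\ind_{\mathcal X}$ in $G_N'$, and the proof is complete.
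\end{proof}

\section{Proof of Theorem \ref{thm:max}}\label{sec:max}

In this section $N$ runs over the large powers of $2$, and $P_N=h'(N)$. Note that $P_N$ grows geometrically. Let
\begin{align*}
\mu_N=\frac1N\sum_{N\le n\le2N}\ind_{\{a_n\}}.
\end{align*}
Then $\mu_N\le K_N$, and $\mu_N$ is supported in $[0,C_0NP_N]$. By positivity and homogeneity, it suffices to find a constant $C$ such that
\begin{align}\label{eq:goal}
|\{x:\sup_N\mu_N*f(x)>C\}|\lesssim\|f\|_{\ell^1}\qquad\text{for }0\le f\in\ell^1(\Z).
\end{align}

\subsection*{Step 1. The decomposition}
Let $Q$ run over the maximal dyadic intervals of $\Z$ on which the average of $f$ exceeds $1$. Then $\sum_Q|Q|\le\|f\|_{\ell^1}$ and $\sum_{x\in Q}f(x)\le2|Q|$. Outside these intervals $f\le1$, and this part of $f$ contributes at most $2$ to $\mu_N*f$. For $x\in Q$ we write $Q(x)=Q$. Put
\begin{align*}
b_N=\sum_{|Q|\le NP_N}f\,\ind_Q\ind_{\{f\le N\}}.
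\end{align*}
If $|Q|>NP_N$, then $\mu_N*(f\ind_Q)$ is supported in a fixed dilate of $Q$. The supports of the functions $\mu_N*(f\ind_{\{f>N\}})$ have total size at most $\sum_N2N|\{f>N\}|\lesssim\|f\|_{\ell^1}$. So outside a set of size $O(\|f\|_{\ell^1})$ we have, for all $N$,
\begin{align*}
\mu_N*f\le2+K_N^0*f+|E_N*b_N|.
\end{align*}
Since $K_N^0(x)\lesssim(NP_N)^{-1}(1+|x|/(NP_N))^{-2}$, the function $\sup_NK_N^0*f$ is dominated by the Hardy--Littlewood maximal function of $f$. By Chebyshev's inequality, \eqref{eq:goal} will follow from
\begin{align}\label{eq:L2}
\sum_N\|E_N*b_N\|_{\ell^2}^2=\sum_N\sum_{x,y}G_N(x-y)b_N(x)b_N(y)\lesssim\|f\|_{\ell^1}.
\end{align}

\subsection*{Step 2. Proof of \eqref{eq:L2}}
We consider the three terms in Proposition \ref{prop:auto}. By Young's inequality, $G_N'$ contributes at most a multiple of
\begin{align*}
\sum_N\frac1N\|b_N\|_{\ell^2}^2\le\sum_xf(x)^2\sum_{N\ge f(x)}\frac1N\lesssim\|f\|_{\ell^1}.
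\end{align*}
The mass of $b_N$ on any interval of length $2C_0NP_N$ is $O(NP_N)$. So the second term contributes $O(\sum_NN^{-\delta}\|f\|_{\ell^1})=O(\|f\|_{\ell^1})$.

In the first term we may assume by symmetry that $|Q(y)|\le|Q(x)|$. The mass of $f$ on the points $y$ with this property and with $|x-y|\le N$ is $O(N+|Q(x)|)$. Hence the first term contributes at most a multiple of
\begin{align*}
\sum_Q\sum_{x\in Q}f(x)\sum_{N:\,NP_N\ge|Q|}\Big(\frac1{P_N}+\frac{|Q|}{NP_N}\Big)\lesssim\|f\|_{\ell^1}.
\end{align*}
This proves \eqref{eq:L2} and Theorem \ref{thm:max}.\qed

\section{Proof of Theorem \ref{thm:neg}}\label{sec:neg}

Fix a large integer $K$. In this section the implied constants do not depend on $K$. For an integer $s=\sum_{i=1}^Kd_i2^{K-i}$ with digits $d_i\in\{0,1\}$, put
\begin{align*}
g(s)=\sum_{i=1}^Kd_i2^{K-i}\log i,\qquad\pi_\tau(s)=g(s)-\tau s.
\end{align*}
The next lemma says that the projection $\pi_\tau$ compresses the graph of $g$ by a factor of about $e^\tau$.

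\begin{lem}\label{lem:perron}
Let $m$ be an integer with $\log K\le m\le K/4$, and let $I_m=[\log m,\log2m]$.
\begin{enumerate}
\item[(i)] For $\tau\in I_m$, the set $\{\pi_\tau(s):0\le s<2^K\}$ is covered by $O(2^K/m)$ unit intervals.
\item[(ii)] Let $\mathcal P_m$ be the set of pairs $s\ne s'$ such that $|\pi_\tau(s)-\pi_\tau(s')|\le7$ for some $\tau\in I_m$. Then $\sum_{(s,s')\in\mathcal P_m}|s-s'|^{-1}\lesssim m2^K$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $p=\lfloor e^\tau\rfloor\in[m,2m]$. For $i>p$ we have $0\le\log i-\tau\le(i-p)/p$. So once $d_1,\dots,d_p$ are fixed, $\pi_\tau(s)$ varies in an interval of length at most $2^{K-p+1}/p$. Since $p\le K/2$, this proves (i).

For (ii), consider the pairs whose first different digit is the $i$-th. They satisfy $|s-s'|<2^{K-i+1}$ and
\begin{align*}
\pi_\tau(s)-\pi_\tau(s')=(\log i-\tau)(s-s')+O(2^{K-i}/i).
\end{align*}
The two points lie on opposite sides of the midpoint of one of $2^{i-1}$ dyadic intervals. So at most $2^ik$ such pairs have $|s-s'|=k$. Thus each $i\in[m/2,4m]$ contributes $O(2^K)$ to the sum. For the other $i$ we have $|\log i-\tau|\ge\log2$, so the pairs in $\mathcal P_m$ satisfy $|s-s'|\lesssim1+2^{K-i}/i$, and they contribute $O(2^i+2^K/i)$. The total is $O((m+\log K)2^K)$.
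\end{proof}

We now embed this configuration in $\Z$. Let $N$ be an integer which is large in terms of $K$, and put
\begin{align*}
\sigma=Nh''(N),\qquad u=\lceil1/\sigma\rceil,\qquad w=u\sigma.
\end{align*}
By Lemma \ref{lem:h}(ii), $u=N^{o(1)}$ and $1\le w\le1+\sigma=o(h'(N))$. Define
\begin{align*}
y(s)=\lfloor uh'(N)s+wg(s)\rfloor,\qquad f=\sum_{0\le s<2^K}\ind_{[y(s),\,y(s)+w)\cap\Z}.
\end{align*}
Then $\|f\|_{\ell^1}=2^K\lceil w\rceil$.

Let $N\le n\le KN$ and $\tau_n=\log(n/N)$. Since $u^2\sigma/N\to0$, Taylor's formula and \eqref{eq:slope} give
\begin{align*}
h(n-us)=h(n)-uh'(N)s-w\tau_ns+o(w)
\end{align*}
as $N\to\infty$, uniformly in $n$ and $s$. Hence for large $N$
\begin{align}\label{eq:embed}
|a_{n-us}+y(s)-h(n)-w\pi_{\tau_n}(s)|\le3w.
\end{align}
Let $f_n=\sum_s\ind_{B(n,s)}$, where $B(n,s)=(a_{n-us}+y(s)+[0,w))\cap\Z$. By \eqref{eq:embed}, $f_n$ is supported within distance $O(w2^K\log K)=o(h'(N))$ of $h(n)$. As $h(n+1)-h(n)\ge h'(N)$, the functions $f_n$ with $N\le n\le KN$ have disjoint supports.

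For $m$ as in Lemma \ref{lem:perron}, put $F_m=\sum_{mN\le n<2mN}f_n$. The map $(n,s)\mapsto(n-us,s)$ is injective, so
\begin{align}\label{eq:dom}
F_m(x)\le\sum_{n_0\le n\le2mN}f(x-a_n)\lesssim mN\,\mathcal M_hf(x).
\end{align}
We claim that
\begin{align}\label{eq:three}
\|F_m\|_{\ell^1}=mN\|f\|_{\ell^1},\qquad|\operatorname{supp}F_m|\lesssim N\|f\|_{\ell^1},\qquad\|F_m\|_{\ell^2}^2\lesssim m^2N\|f\|_{\ell^1}.
\end{align}
The first relation is clear. The second follows from \eqref{eq:embed} and Lemma \ref{lem:perron}(i), which give $|\operatorname{supp}f_n|\lesssim w2^K/m$.

For the third, suppose that $s\ne s'$ and that $B(n,s)$ meets $B(n,s')$. By \eqref{eq:embed}, $|\pi_{\tau_n}(s)-\pi_{\tau_n}(s')|\le7$. So $(s,s')\in\mathcal P_m$, and $\tau_n$ lies in an interval of length $14/|s-s'|$ determined by the pair. For $N\ge2^K$ this leaves $O(mN/|s-s'|)$ values of $n$. By Lemma \ref{lem:perron}(ii),
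\begin{align*}
\|F_m\|_{\ell^2}^2=\sum_n\|f_n\|_{\ell^2}^2\lesssim w\,mN\Big(2^K+\sum_{(s,s')\in\mathcal P_m}\frac1{|s-s'|}\Big)\lesssim m^2N\|f\|_{\ell^1}.
\end{align*}

Let $c_1>0$ be a small constant. By the first two relations in \eqref{eq:three}, the set $E_m=\{F_m>c_1m\}$ carries at least half of the mass of $F_m$. The third relation and the Cauchy--Schwarz inequality then give $|E_m|\gtrsim N\|f\|_{\ell^1}$. By \eqref{eq:dom}, $\mathcal M_hf>c_2/N$ on $E_m$ for some constant $c_2>0$.

Finally, let $m$ run over the powers of $2$ in $[\log K,K/4]$. There are $\gtrsim\log K$ of them, and the sets $E_m$ are disjoint. Therefore
\begin{align*}
\frac{c_2}N\,\big|\{x:\mathcal M_hf(x)>c_2/N\}\big|\gtrsim\|f\|_{\ell^1}\log K.
\end{align*}
Since $K$ is arbitrary, $\mathcal M_h$ is not of weak type $(1,1)$.\qed

\end{document}
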